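\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\n}[1]{\|#1\|}
\newcommand{\rel}[1]{\left[\!\left[#1\right]\!\right]}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb S^1}
\newcommand{\nn}{\mathbf n}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ot}{\widetilde O}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
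\numberwithin{equation}{section}

\title[Weakly damped internal waves]{Weakly damped internal waves in a two-dimensional aquarium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine where the eigenvalues of the viscous internal wave equation with no-slip walls accumulate in $(0,1)$ as the viscosity $\nu$ goes to $0$. In a real-analytic $\lambda$-simple aquarium, they accumulate at $\lambda$ if and only if the chess billiard has a trajectory with zero Lyapunov exponent. For non-degenerate parabolic trajectories that avoid characteristic points, we compute all the eigenvalues within $O(\sqrt\nu)$ of $\lambda$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Settings and main results}

Let $\Omega\subseteq\R^2$ be a bounded simply connected domain with real-analytic boundary. Small free motions of a stratified fluid of viscosity $\nu>0$ that fills $\Omega$ are modelled by
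\[
\partial_t^2\Delta u+\partial_{x_2}^2u-\nu\partial_t\Delta^2u=0,\qquad u_{|\partial\Omega}=0,\quad(\dd u)_{|\partial\Omega}=0 .
\]
The solutions of the form $e^{-i\omega t}u(x)$ correspond to the kernel of
\[
P_{\omega,\nu}=\partial_{x_2}^2-\omega^2\Delta+i\omega\nu\Delta^2:\ H^4(\Omega)\cap H_0^2(\Omega)\to L^2(\Omega).
\]
We call $\omega\neq0$ an \emph{eigenvalue} if this kernel is non-trivial. Eigenvalues satisfy $\im\omega<0$, and $-\im\omega$ is the damping rate of the mode. We let $\mathcal N_\nu(\lambda,r)$ be the number of eigenvalues with $|\omega-\lambda|<r$. They are counted with algebraic multiplicity, that is, as zeros of the determinant \eqref{eq:det}.

Which frequencies $\lambda\in(0,1)$ carry weakly damped modes when $\nu$ is small? At frequency $\lambda$, inviscid waves travel in two fixed directions, and their reflections on the wall define a diffeomorphism $b$ of $\partial\Omega$, the chess billiard map. This requires $\Omega$ to be $\lambda$-simple, which is true for all $\lambda$ if $\partial\Omega$ has positive curvature. The frequency $\lambda$ is Morse--Smale if $b$ has periodic points and all of them are hyperbolic (see \S\ref{ss:gen} for the definitions). J\'ez\'equel and Wang showed that the eigenvalues stay away from such frequencies.

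\begin{theoremA}[{\cite[Theorem 1]{JW}}]
If $\lambda$ is Morse--Smale, there is $\delta>0$ such that $\mathcal N_\nu(\lambda,\delta)=0$ for all $\nu\in(0,\delta)$.
\end{theoremA}

Our main result is that they accumulate at every other frequency.

\begin{theorem}\label{th:main}
There is an absolute constant $c_*>0$ with the following property. Suppose that $\Omega$ is $\lambda$-simple and that $\lambda$ is not Morse--Smale. Then for every $\delta>0$,
\[
\mathcal N_\nu(\lambda,\delta)\geq\nu^{-c_*}\quad\text{for all sufficiently small }\nu>0 .
\]
If moreover $b$ has a periodic point, then $\mathcal N_\nu(\lambda,\nu^{c_*})\geq\nu^{-c_*}$ for all sufficiently small $\nu>0$.
\end{theorem}

No arithmetic or genericity assumption is made. The rotation number may be Liouville, and periodic trajectories may be degenerate, come in families, or pass through points where a ray is tangent to the wall. The two theorems together give a dynamical description of the limiting spectrum.

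\begin{corollary}\label{cor}
If $\Omega$ is $\lambda$-simple, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item the distance from $\lambda$ to the set of eigenvalues goes to $0$ as $\nu\to0$;
\item it goes to $0$ along some sequence $\nu_k\to0$;
\item $\lambda$ is not Morse--Smale;
\item some forward trajectory of $b$ has zero Lyapunov exponent.
\end{enumerate}
If $\partial\Omega$ has positive curvature, these $\lambda\in(0,1)$ form a set of positive Lebesgue measure.
\end{corollary}

Our second result locates individual eigenvalues. A periodic point $p_0$ of minimal period $n$ is \emph{parabolic} if $(b^n)'(p_0)=1$. Let $p_0,p_1,\dots,p_{2n}=p_0$ be the vertices of the closed ray $\mathcal O$ issued from $p_0$, ordered so that $p_1=\gamma^-_\lambda(p_0)$ and $p_2=b(p_0)$. Take derivatives along $\partial\Omega$ with respect to positively oriented arclength, and let $\nn=(\nn_1,\nn_2)$ be the inward unit normal. For $1\le j\le2n$, let $l_j$ be the length of the side $[p_{j-1},p_j]$, let $\alpha_j\in(0,\pi)$ be its angle with the wall at $p_j$, and put
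\[
\sigma_j=\Big|\frac{\dd p_j}{\dd p_0}\Big|,\qquad\rho_j=\sigma_j\sin\alpha_j,\qquad k_j=\sqrt{\frac{\lambda^2-\nn_2(p_j)^2}{i\lambda}} .
\]
Square roots have positive real part. Thus $\rho_j$ is the relative width of a thin beam along the $j$th side. With $M=\sum_jl_j\rho_j^{-1}$ and $N=\sum_jl_j\rho_j^{-3}$, define for $q=0,1,2,\dots$
\begin{equation}\label{eq:ladder}
\zeta_{\mathcal O,q}=-\frac i{2M}\Bigg((2q+1)\sqrt{-iN\sqrt{1-\lambda^2}\,(b^n)''(p_0)}-\sum_{j=1}^{2n}\frac{4(1-\lambda^2)}{\sigma_jk_j^3}\Bigg).
\end{equation}

\begin{theorem}\label{th:ladder}
Suppose that $\Omega$ is $\lambda$-simple, that $b$ has parabolic points, and that each of them is non-characteristic and satisfies $(b^n)''\neq0$. Let $\mathcal O$ range over the finitely many parabolic closed rays, and let $R>0$ be different from all $|\zeta_{\mathcal O,q}|$. For small $\nu$, the eigenvalues with $|\omega-\lambda|<R\sqrt\nu$, repeated according to multiplicity, are in bijection with the pairs $(\mathcal O,q)$ such that $|\zeta_{\mathcal O,q}|<R$, and
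\[
\omega_{\mathcal O,q}=\lambda+\sqrt\nu\,\zeta_{\mathcal O,q}+o(\sqrt\nu).
\]
\end{theorem}

The first term in \eqref{eq:ladder} comes from a shear layer of width $\nu^{1/4}$ around $\mathcal O$. The second comes from wall layers of width $\nu^{1/2}$ at the vertices. Both contribute to the damping at leading order.

\begin{remark}
For an example, take the domain $r<1+\eta\cos6\phi$ with $\eta\neq0$ small, and $\lambda/\sqrt{1-\lambda^2}=(1+\eta)/(1-\eta)$. By symmetry, the rhombus with vertices on the axes is a parabolic closed ray. A first order computation gives $b^2(\phi)=\phi+16\eta(1-\cos4\phi)+O_{C^2}(\eta^2)$, so Theorem~\ref{th:ladder} applies.
\end{remark}

\begin{remark}
The exponent $c_*$ given by our proof is small and certainly not optimal. At degenerate or characteristic parabolic points, Theorem~\ref{th:main} gives eigenvalues but we do not obtain their asymptotics.
\end{remark}

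\subsection{Context}

From computations for inertial waves in spherical shells, Rieutord, Georgeot and Valdettaro \cite{RGV00,RGV01} proposed that the least damped modes avoid the frequency bands of attractors and gather where the Lyapunov exponent vanishes. They then derived formally, in a two-dimensional model, a harmonic oscillator quantization at scale $\sqrt\nu$ \cite{RVG02}. See \cite{RV18} for later numerics and \cite{BBSM} for a formal study of wall friction. Theorem~A is the first half of this scenario for the planar equation. Theorem~\ref{th:main} is the second half, and Theorem~\ref{th:ladder} is a no-slip version of the quantization rule. We do not treat spherical shells.

The inviscid problem was analysed by Dyatlov, Wang and Zworski \cite{DWZ} at Morse--Smale frequencies, and by Colin de Verdi\`ere and Li \cite{CL} for Diophantine rotation numbers. For models without boundary, Galkowski and Zworski \cite{GZ} proved that viscous eigenvalues converge to resonances, assuming the existence of an escape function. We know of no earlier theorem on the viscous spectrum of a general aquarium outside the Morse--Smale case.

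Several tools are borrowed from other settings. The principle that a singularity of a trace forces the existence of nearby eigenvalues comes from the theory of resonances, see Sj\"ostrand \cite{Sj01}. Schwarzian derivatives are known to describe variations of determinants under conformal welding \cite{TT}. The annulus in \S\ref{ss:univ} is the one that defines Arnold's complex rotation number, whose boundary values were described by Buff and Goncharuk \cite{BG}. The deformation in \S\ref{ss:deform} is a degenerate version of that of \cite[\S2]{JW}, which we use in the manner of Aguilar and Combes \cite{AC}.

\subsection{Strategy of proof}

The operator $P_{\omega,\nu}$ is far from normal, so approximate eigenfunctions do not imply the existence of eigenvalues. We work instead with a determinant $\mathcal D_\nu(\omega)$, and we compute its asymptotics only for $\im\omega\ge\nu^{c}$, where the problem is coercive. There, $\partial_\omega\log\mathcal D_\nu$ is essentially the sum of divergent local terms and of an inviscid term $F_\Omega(\omega)$. The latter is explicit, because the inviscid Green function is the logarithm of a cross-ratio of conformal welding maps. Univalent function theory shows that $F_\Omega$ blows up at least like $|\omega-\lambda|^{-3/2}$ when there is a parabolic point.

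The local terms are much larger than $F_\Omega$, and they involve the degenerate wall layers at characteristic points. We never compute them. They cancel exactly against those of three other domains that have the same Gauss map as $\Omega$ and for which $\lambda$ is Morse--Smale. By Theorem~A these domains have no eigenvalues near $\lambda$, so the blow-up must be caused by eigenvalues of $\Omega$.

For Theorem~\ref{th:ladder}, a complex deformation makes the equation coercive with a weight that vanishes quadratically on the parabolic rays. This confines solutions to beams of width $\nu^{1/4}$. Testing against explicit beams, we show that the rescaled resolvent is approximated in norm by the resolvent of a complex harmonic oscillator.

\subsection{Structure of the paper}

In \S\ref{s:geom} we recall the chess billiard and build the comparison domains. In \S\ref{s:inv} we define $F_\Omega$ and find its singularities. In \S\ref{s:trace} we prove the trace formula and deduce Theorem~\ref{th:main} and Corollary~\ref{cor}. Theorem~\ref{th:ladder} is proved in \S\ref{s:ladder}. Throughout, $\lambda$ is fixed and $\Omega$ is $\lambda$-simple.

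\section{Geometric and dynamical preliminaries}\label{s:geom}

We collect in \S\ref{ss:gen} what we need from \cite[\S\S2.1--2.2]{DWZ}. The new result of this section is Proposition~\ref{p:compare}.

\subsection{Generalities}\label{ss:gen}

Let $z:\T=\R/\mathbb Z\to\partial\Omega$ be a positively oriented real-analytic parametrization. We write $\kappa$ for the curvature, $\dd s$ for arclength, $d(x)$ for the distance to $\partial\Omega$, and a dot for $\partial_\omega$. For $\omega\in\C$ near $\lambda$, set
\[
\ell^\pm_\omega(x)=\pm\frac{x_1}\omega+\frac{x_2}{\sqrt{1-\omega^2}},\qquad L_\omega^\pm=\tfrac12\big(\pm\omega\partial_{x_1}+\sqrt{1-\omega^2}\,\partial_{x_2}\big),\qquad Z_\omega^\pm=\ell_\omega^\pm\circ z .
\]
We often omit the index $\omega$. The bases $(\ell^+,\ell^-)$ and $(L^+,L^-)$ are dual. With $\beta=(2\omega(1-\omega^2))^{-1}$,
\begin{equation}\label{eq:basic}
P_{\omega,0}=4L^+L^-,\quad\dd\ell^+\wedge\dd\ell^-=\frac{2\,\dd x}{\omega\sqrt{1-\omega^2}},\quad\dot\ell^\pm=(2\omega^2-1)\beta\ell^\pm+\beta\ell^\mp .
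\end{equation}

\begin{definition}[\cite{DWZ}]
The domain $\Omega$ is \emph{$\lambda$-simple} if each $Z_\lambda^\pm$ has exactly two critical points, both non-degenerate. These four points are called \emph{characteristic}. We then let $\gamma_\lambda^\pm$ be the orientation reversing involution with $Z^\pm_\lambda\circ\gamma^\pm_\lambda=Z_\lambda^\pm$, and $b=b_\lambda=\gamma_\lambda^+\circ\gamma_\lambda^-$. We say that $\lambda$ is \emph{Morse--Smale} if $\Omega$ is $\lambda$-simple, $b$ has periodic points, and none of them is parabolic.
\end{definition}

The map $b$ has no fixed point, and all its periodic points have the same minimal period $n$. By \cite[Lemma 2.1]{DWZ},
\begin{equation}\label{eq:sign}
\sign(Z_\lambda^\mp\circ\gamma_\lambda^\pm-Z_\lambda^\mp)=\pm\sign(Z_\lambda^\pm)' .
\end{equation}
Apply the implicit function theorem to the divided differences of $Z^\pm_\omega$. It shows that $\gamma_\omega^\pm(\theta)$, and hence $b_\omega(\theta)$, extend holomorphically to $\omega$ near $\lambda$ and $\theta$ in a fixed annulus $\mathbb A$ around $\T$. In $\mathbb A$, the fibres of $Z_\omega^\pm$ are the orbits of $\gamma_\omega^\pm$. Differentiating $Z^\pm\circ\gamma^\pm=Z^\pm$ in $\omega$ gives
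\begin{equation}\label{eq:W}
W^\pm:=\pm\dot\gamma^\pm\circ\gamma^\pm=\pm\beta\,\frac{Z^\mp\circ\gamma^\pm-Z^\mp}{(Z^\pm)'} .
\end{equation}
For real $\omega$ and $\theta$ we have $W^\pm>0$ by \eqref{eq:sign}; at characteristic points both terms of the fraction have simple zeros. Consequently $\dot b>0$.

Let $\Gamma$ be the abstract infinite dihedral group generated by $\gamma^+$ and $\gamma^-$. Its elements are the powers of $b$ and the \emph{reflections}, which are conjugate to $\gamma^\pm$. For $\gamma\in\Gamma$ we write $\gamma_\omega$ for the corresponding map.

\begin{lemma}\label{l:dense}
If $b_\lambda$ has no periodic point, then $\lambda$ is a limit of frequencies $\lambda'$ such that $\Omega$ is $\lambda'$-simple and $b_{\lambda'}$ has a parabolic point.
\end{lemma}

\begin{proof}
Simplicity is an open condition. By \cite[\S2.2]{DWZ}, the rotation number is continuous in the frequency, it is locally constant at Morse--Smale frequencies, and it is rational on any interval where it is constant. So it takes a rational value at some $\lambda''$ arbitrarily close to $\lambda$. Let $\lambda'$ be the point between $\lambda$ and $\lambda''$ that is closest to $\lambda$ among those with this rotation number. Then $b_{\lambda'}$ has periodic points and $\lambda'$ is not Morse--Smale.
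\end{proof}

\subsection{Comparison domains}

A \emph{local term} is a function of the domain of the form
\[
\mathcal T(\Omega)=c_0|\Omega|+\int_{\partial\Omega}\big(c_1(\nn)+\kappa\,c_2(\nn)\big)\,\dd s,
\]
where $c_0\in\C$ and the bounded functions $c_1,c_2$ do not depend on $\Omega$. They may depend on other parameters. Constants are local terms, since $\int\kappa\,\dd s=2\pi$.

\begin{proposition}\label{p:compare}
There are domains $\Omega_1,\Omega_2,\Omega_3$ with real-analytic boundary, for which $\lambda$ is Morse--Smale, and real numbers $\beta_1,\beta_2,\beta_3$ such that
\[
\rel{\mathcal T}:=\mathcal T(\Omega)-\sum_{i=1}^3\beta_i\mathcal T(\Omega_i)
\]
vanishes for every local term $\mathcal T$.
\end{proposition}

\begin{proof}
Use $(\ell_\lambda^+,\ell_\lambda^-)$ as coordinates. The vector $z'$ turns once and is parallel to an axis at exactly four points. These points therefore cut $\T$ into four arcs, on which the direction of $z'$ covers the four open quadrants in turn. Choose a point $\theta_j$ in each arc, and $c_j>0$, such that the vectors $c_jz'(\theta_j)$ are $(2,1),(-1,2),(-2,-1),(1,-2)$. They are the sides of a tilted square.

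Let $\varrho=\sum_j\tilde c_j\mathcal P(\cdot-\theta_j)$, where $\mathcal P$ is a Poisson kernel close to the Dirac mass. Since two of the sides are independent, we may choose $\tilde c_j$ close to $c_j$ with $\int\varrho z'=0$. Let $z_0$ be a primitive of $\varrho z'$. As $\mathcal P$ concentrates, the four arcs of $z_0$ converge to the sides of the square, and their tangent directions converge away from the corners. On two adjacent arcs one coordinate is strictly monotone, and opposite arcs are far apart. Hence $z_0$ is a simple closed curve. It bounds a $\lambda$-simple domain because $\varrho>0$.

The chess billiard of $z_0$ converges uniformly to that of the square, and the convergence is $C^1$ along rays that avoid the corners. For the square, a fixed point of $b^2$ is a vertex of an inscribed, possibly flat, rectangle parallel to the axes. Such a rectangle has one vertex on each closed side, so it corresponds to a fixed point of an affine map of slope $16$. Thus there is at most one. The symmetry of order four provides one, whose vertices are not corners. It follows that, for $z_0$, the map $b^2$ has fixed points and all their multipliers are close to $16^{\pm1}$. So $\lambda$ is Morse--Smale for $z_0$, and also for $z_t=(1-t)z_0+tz$ when $t$ is small.

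For $t\in[0,1]$, the vector $z_t'$ is a positive multiple of $z'$. Hence $\nn$ and $\kappa\,\dd s$ do not depend on $t$, and $\dd s$ is affine in $t$. The enclosed area is quadratic in $t$. A local term is therefore a polynomial of degree at most $2$ in $t$. Lagrange interpolation expresses its value at $t=1$ through its values at three fixed small $t$.
\end{proof}

\section{Singularities of the inviscid trace}\label{s:inv}

In this section $\omega$ is close to $\lambda$ and $\im\omega>0$. The maps $\ell^+,\ell^-:\R^2\to\C$ are then isomorphisms, which respectively preserve and reverse orientation. Glue $\ell^+(\overline\Omega)$ to $\ell^-(\overline\Omega)$ by identifying $Z^+(\theta)$ with $Z^-(\theta)$. The gluing is analytic, so the result is a Riemann surface of genus zero. By uniformization, there are univalent meromorphic functions $\Phi^\pm$ near $\ell^\pm(\overline\Omega)$ that map $\ell^\pm(\Omega)$ onto the two sides of a Jordan curve, with
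\[
\Phi:=\Phi^+\circ Z^+=\Phi^-\circ Z^-\quad\text{near }\T .
\]
They are unique up to a common M\"obius map. Let $Sf=(f''/f')'-\frac12(f''/f')^2$ be the Schwarzian derivative, and define
\begin{equation}\label{eq:F}
F_\Omega(\omega)=\frac i{24\pi}\sum_\pm\int_{\T}W^\pm\,(S\Phi-SZ^\pm)\,\dd\theta .
\end{equation}

Assume for the rest of the section that $b_\lambda$ has periodic points. Let $g_\omega$ be the lift of $b_\omega^n$ such that $D(\theta)=g_\lambda(\theta)-\theta$ has real zeros. Let $m$ be the largest order of these zeros, with $m=\infty$ if $D\equiv0$. Thus $m=1$ exactly when $\lambda$ is Morse--Smale.

\begin{proposition}\label{p:sing}
Let $\omega=\lambda+\epsilon\zeta$ with $|\zeta-i|\le\frac12$ and $\epsilon\to0^+$. If $m=1$, then $F_\Omega(\omega)=O(\epsilon^{-1}|\log\epsilon|)$. If $m\geq2$, then $\epsilon^{2-1/m}F_\Omega(\omega)$ is uniformly bounded and converges pointwise to $c\,\zeta^{1/m-2}$ for a constant $c\neq0$.
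\end{proposition}

\subsection{Univalence of the welding map}\label{ss:univ}

Let $\omega$ be as in Proposition~\ref{p:sing}. We use the Kraus--Nehari bound \cite[\S II.1]{Lehto}: if $f$ is meromorphic and injective on a disc of radius $r$, then $|Sf|\le6r^{-2}$ at its centre.

By \eqref{eq:W}, the curve $\gamma^\pm_\omega(\T)$ is a graph over $\T$ whose height is comparable to $\pm\epsilon$. Let $U^\pm$ be the closed annulus between this curve and $\T$. By the argument principle, $Z^\pm$ maps $U^\pm$ two-to-one onto $\ell^\pm(\overline\Omega)$. So $\Phi$ extends to a neighbourhood of $U^\pm$ as the $\gamma^\pm_\omega$-invariant function $\Phi^\pm\circ Z^\pm$. Let $U$ be $U^+\cup U^-$ without its upper boundary. Two distinct points of $U$ with the same image under $\Phi$ are exchanged by $\gamma_\omega^+$ or $\gamma_\omega^-$. In particular $\Phi$ is injective on discs of radius $c\epsilon$ centred on $\T$, and
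\begin{equation}\label{eq:trivial}
|S\Phi|\le C\epsilon^{-2}\quad\text{on }\T .
\end{equation}

The map $b_\omega$ sends the lower boundary of $U$ to the upper one, and $\Phi\circ b_\omega=\Phi$ near the lower boundary. An orbit segment of $b_\omega$ in $\mathbb A$ that starts below $\T$ and ends above $\T$ meets $U$ exactly once. Extending $\Phi$ by invariance, we obtain the following.

\begin{enumerate}[label=$(\ast)$]
\item Let $B$ be a disc centred on $\T$. Suppose that $b_\omega^k(B)\subseteq\mathbb A$ for $-K'\le k\le K$, that $b_\omega^{-K'}(B)$ lies below $\T$, and that $b_\omega^K(B)$ lies above $\T$. Then $\Phi$ extends meromorphically to $B$. If $\theta,\theta'\in B$ and $\Phi(\theta)=\Phi(\theta')$, then $b_\omega^k\theta=\iota_\omega b_\omega^l\theta'$ for some $k,l\in[-K',K]$ and $\iota\in\{1,\gamma^+,\gamma^-\}$.
\end{enumerate}

We first apply this away from the periodic points.

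\begin{lemma}\label{l:wander}
Let $I=(\theta_0-r,\theta_0+r)$. If the arcs $\gamma_\lambda(I)$, $\gamma\in\Gamma$, are pairwise disjoint, then $|S\Phi(\theta_0)|\le C(\epsilon+r)^{-2}$, with $C$ independent of $I$.
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small constant. By \eqref{eq:trivial} we may assume $\epsilon\le\eta r$. Put $\theta_k=b_\lambda^k(\theta_0)$ and $r_k=r\,(b_\lambda^k)'(\theta_0)$. The arcs $b_\lambda^k(I)$ have total length at most $1$. Hence the maps $b_\lambda^k$ have uniformly bounded distortion on $I$, and $\sum_kr_k\le C$.

For $|\xi_0|<\eta^2$, write $b_\omega^k(\theta_0+r\xi_0)=\theta_k+r_k\xi_k$. By Taylor's formula,
\[
\xi_{k+1}=\xi_k+\frac\epsilon{r_{k+1}}\big(\zeta\,\dot b_\lambda(\theta_k)+O(\epsilon+|\xi_k|)\big)+O(r_k|\xi_k|^2).
\]
Let $K$ be the first integer with $\sum_{k=1}^K\epsilon/r_k\geq\eta$. Consecutive $r_k$ are comparable, so this sum is at most $C\eta$. If $\eta$ is small, induction gives $|\xi_k|\le C\eta$ for $k\le K$. Since $\dot b_\lambda>0$, we also get $\im\xi_K\geq c\eta-C\eta^2>0$. The same argument for $b^{-1}$ gives $K'$ with $\im\xi_{-K'}<0$.

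So $(\ast)$ applies to the disc $B$ of centre $\theta_0$ and radius $\eta^2r$. For $k\in[-K',K]$ we have $\epsilon\le C\eta r_k$. Hence $\iota_\omega b_\omega^k(B)$ lies within $C\eta r_k$ of $\iota_\lambda\theta_k$, and its real part lies in $\iota_\lambda b_\lambda^k(I)$. By disjointness, the relation in $(\ast)$ forces $\iota=1$ and $k=l$. Thus $\Phi$ is injective on $B$.
\end{proof}

Near a parabolic point, $\Phi$ looks like an exponential.

\begin{lemma}\label{l:blow}
Let $D(\theta_*)=D'(\theta_*)=0$. Let $\theta_\epsilon\to\theta_*$ be real, with $D(\theta_\epsilon)/\epsilon\to\delta\in\R$. If $\theta_*$ is fixed by a reflection, assume that $|\theta_\epsilon-\theta_*|/\epsilon\to\infty$. Then
\[
\epsilon^2S\Phi(\theta_\epsilon)\to2\pi^2\varpi^{-2},\qquad\varpi=\delta+\zeta\,\dot g_\lambda(\theta_*).
\]
\end{lemma}

\begin{proof}
In the variable $\xi=(\theta-\theta_\epsilon)/\epsilon$, the map $g_\omega$ converges locally uniformly to $\xi\mapsto\xi+\varpi$, and $\im\varpi>0$. For each $R$ and small $\epsilon$, property $(\ast)$ therefore applies to $\{|\xi|<R\}$, with $K,K'$ independent of $\epsilon$.

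Two points of this disc with the same image are related by some $\gamma_\omega$, with $\gamma$ in a fixed finite subset of $\Gamma$. Then $\gamma_\lambda\theta_\epsilon=\theta_\epsilon+O(\epsilon)$, so $\gamma_\lambda$ fixes $\theta_*$ if $\epsilon$ is small. A reflection has derivative $-1$ at its fixed points and would give $\theta_\epsilon-\theta_*=O(\epsilon)$. Hence $\gamma$ is a power of $b^n$.

In particular $\xi\mapsto\Phi(\theta_\epsilon+\epsilon\xi)$ is injective on discs of radius $|\varpi|/3$, and its Schwarzian is locally bounded. After M\"obius normalization, a subsequence converges to a locally injective meromorphic function on $\C$. The limit is $\varpi$-periodic, and by Hurwitz's theorem it is injective modulo $\varpi\mathbb Z$. It is thus a M\"obius function of $e^{2\pi i\xi/\varpi}$, and its Schwarzian is $2\pi^2\varpi^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:sing}}

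The poles of $SZ^\pm$ are the fixed points of $\gamma_\omega^\pm$, which lie in $\{\pm\im\theta>0\}$. Moving the contour to the other side shows that the terms $SZ^\pm$ contribute $O(1)$ to \eqref{eq:F}. It remains to study $\int W\,S\Phi\,\dd\theta$, where $W=W^++W^-$.

If $m=\infty$, only finitely many points are fixed by reflections. By \eqref{eq:trivial} and Lemma~\ref{l:blow},
\[
\epsilon^2\int W\,S\Phi\,\dd\theta\to2\pi^2\zeta^{-2}\int W_\lambda\,\dot g_\lambda^{-2}\,\dd\theta,
\]
as required.

Let $m<\infty$. Choose a finite set made of the non-periodic characteristic points and of one point in each component of $\{D\neq0\}$. Its orbit $\mathcal Z$ under $\Gamma$ is a finite union of orbits of $g_\lambda$. It cuts $\{D\ne0\}$ into open arcs, which are permuted by $\Gamma$. A power of $b$ that preserves an arc fixes its endpoints, so it is trivial. A reflection that preserves an arc would have a fixed point inside, but such a point belongs to $\mathcal Z$. So the images of each arc $J$ are pairwise disjoint, and Lemma~\ref{l:wander} gives
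\[
\int_J|S\Phi|\le C\int_J(\epsilon+\dist(\theta,\partial J))^{-2}\,\dd\theta\le C\epsilon^{-1}.
\]

Along an orbit converging to a zero of order $m'\geq2$, the value of $|D|$ after $k$ steps is $O(k^{-m'/(m'-1)})$. For $m'=1$ it decays exponentially. So the number of arcs that meet $\{|D|\geq t\}$ is $O(t^{1/m-1})$ if $m\geq2$, and $O(|\log t|)$ if $m=1$. When $m=1$, we take $t=\epsilon$ and use \eqref{eq:trivial} on the remaining set, whose measure is $O(\epsilon)$. This proves the first claim.

When $m\geq2$, multiply the integral by $\epsilon^{2-1/m}$ and let $R$ be large. The set $\{|D|\geq R\epsilon\}$ contributes $O(R^{1/m-1})$. By \eqref{eq:trivial}, its complement contributes $O_R(1)$, and only $o(1)$ near zeros of order less than $m$. Near a zero $\theta_*$ with $D\sim a_*(\theta-\theta_*)^m$, put $\theta=\theta_*+\epsilon^{1/m}y$ and apply Lemma~\ref{l:blow} for $y\neq0$. Letting $\epsilon\to0$ and then $R\to\infty$, we find the limit $-2\pi^2f'(\zeta)$, where
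\[
f(\zeta)=\sum_{\theta_*}\frac{W_\lambda(\theta_*)}{\dot g_\lambda(\theta_*)}\int_\R\frac{\dd y}{a_*y^m+\zeta\dot g_\lambda(\theta_*)} .
\]
This function is holomorphic and homogeneous of degree $1/m-1$ in the upper half-plane, and $\im f<0$. So it is a non-zero multiple of $\zeta^{1/m-1}$.\qed

\section{A trace formula at low viscosity}\label{s:trace}

Write $\nabla^*=-\dv$ and
\[
Q=Q_{\omega,\nu}=\omega^{-1}P_{\omega,\nu}=\nabla^*A_\omega\nabla+i\nu\Delta^2,\qquad A_\omega=\operatorname{diag}(\omega,\omega-\omega^{-1}).
\]
Let $K_\nu=\nabla(i\nu\Delta^2)^{-1}\nabla^*$, where the inverse takes values in $H_0^2(\Omega)$. This operator maps $L^2(\Omega;\C^2)$ to $H^2$, so it is Hilbert--Schmidt, with norm $O(\nu^{-1})$. The eigenvalues are the zeros of the regularized determinant \cite[Chapter 9]{Simon}
\begin{equation}\label{eq:det}
\mathcal D_\nu(\omega)={\det}_2(I+K_\nu A_\omega).
\end{equation}

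In this section $\omega$ lies in a small fixed disc around $\lambda$, and $\im\omega>0$. We write $X\lesssim Y$, or $X=\Ot(Y)$, if $|X|\le C(\im\omega)^{-C_0}Y$. Here $C$ depends on $\lambda$ and on the domain, and $C_0$ is an \emph{absolute} constant. Recall the notation $\rel{\cdot}$ from Proposition~\ref{p:compare}.

\begin{proposition}\label{p:trace}
There are numbers $c_\nu,c_\nu'=O(\nu^{-2})$, independent of $\omega$, such that for small $\nu>0$
\[
\rel{\dot{\mathcal D}_\nu(\omega)/\mathcal D_\nu(\omega)}=\rel{F(\omega)}+c_\nu+c'_\nu\omega^{-2}+\Ot(\nu^{1/36}).
\]
\end{proposition}

We prove energy estimates in \S\ref{ss:energy}, expand the Green function in \S\ref{ss:green}, and compute it for $\nu=0$ in \S\ref{ss:green0}. Proposition~\ref{p:trace} and Theorem~\ref{th:main} are then proved in \S\ref{ss:proof}.

\subsection{Uniform energy estimates}\label{ss:energy}

We allow $0\le\nu\le1$. Set
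\[
\mathcal E(u)=|\nabla u|^2+\nu|\nabla^2u|^2,\qquad\n u_{\nu,B}^2=\int_B\mathcal E(u),\qquad\n u_\nu=\n u_{\nu,\R^2}.
\]
If $O$ is a smooth bounded domain or a half-plane, let $V(O)$ be the completion of $C_c^\infty(O)$ for $\n\cdot_\nu$. The bilinear form of $Q$ is
\[
a(u,v)=\int A_\omega\nabla u\cdot\nabla v+i\nu\,\nabla^2u:\nabla^2v .
\]
It is bounded and $\im a(u,\bar u)\geq\im\omega\,\n u_\nu^2$. So the Lax--Milgram lemma applies, with a constant $\Ot(1)$.

\begin{lemma}\label{l:vv}
Let $O$ be a fixed smooth bounded domain and $\n{f_0}_{L^2}+\n{f_1}_{L^2}\le1$. Let $u\in V(O)$ and $u_0\in H_0^1(O)$ solve $Q_{\omega,\nu}u=f_0+\sqrt\nu\dv f_1$ and $Q_{\omega,0}u_0=f_0$. Then
\[
\n{\nabla(u-u_0)}_{L^2}+\sqrt\nu\n{\nabla^2u}_{L^2}\lesssim\nu^{1/4},\qquad\n u_{\nu,\{d<r\}}\lesssim r^{1/2}\quad\text{for }r\geq\sqrt\nu,
\]
where $d$ is the distance to $\partial O$.
\end{lemma}

\begin{proof}
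The difference quotient proof of boundary regularity uses only coercivity, and gives $\n{u_0}_{H^2}\lesssim1$. By the trace theorem, the $L^2$ norms of $\nabla u_0$ and $u_0$ on $\{d<r\}$ are $\Ot(r^{1/2})$ and $\Ot(r^{3/2})$. This settles the case $\nu=0$.

For $\nu>0$, let $\tilde u=\chi(d/\sqrt\nu)u_0$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $\n{\nabla(\tilde u-u_0)}_{L^2}+\sqrt\nu\n{\nabla^2\tilde u}_{L^2}\lesssim\nu^{1/4}$. Hence $a(u-\tilde u,v)\lesssim\nu^{1/4}\n v_\nu$ for all $v\in V(O)$, and so $\n{u-\tilde u}_\nu\lesssim\nu^{1/4}$. Both estimates follow.
\end{proof}

\begin{lemma}\label{l:lip}
Let $\Pi$ be a half-plane with $0\in\partial\Pi$, and let $B_r=B(0,r)$. If $v\in V(\Pi)$ and $Qv=0$ in $\Pi\cap B_R$, then
\[
\n v_{\nu,B_r}\lesssim\frac rR\n v_{\nu,B_R}\quad\text{for }\sqrt\nu\le r\le R .
\]
\end{lemma}

\begin{proof}
By scaling, assume that $R=1$ and $\n v_{\nu,B_1}=1$. We may take $r$ small. Let $(x_t,x_n)$ be tangential and normal coordinates, and let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. By Poincar\'e's inequality, $Q(\chi v)=[Q,\chi]v=f_0+\sqrt\nu\dv f_1$ in $\Pi$, with $f_0,f_1$ bounded in $L^2$. Lemma~\ref{l:vv} gives $\n{\chi v}_{\nu,\{x_n<r\}}\lesssim r^{1/2}$.

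Tangential difference quotients show that $\partial_{x_t}(\chi v)\in V(\Pi)$, with norm $\Ot(1)$. This function solves the homogeneous equation in $\Pi\cap B_{1/2}$, so it satisfies the same strip estimate in $B_{1/4}$. Sobolev's embedding in $x_t$ now gives $\int_0^r\mathcal E(v)\,\dd x_n\lesssim r$ for $|x_t|\le r$. Integrate in $x_t$.
\end{proof}

\subsection{The regular part of the Green function}\label{ss:green}

Fix $j\in\{1,2\}$. Let $e_\nu$ have Fourier transform $-i\xi_j/q_\nu(\xi)$, where $q_\nu=A_\omega\xi\cdot\xi+i\nu|\xi|^4$. Thus $Qe_\nu=-\partial_j\delta$. For $|\alpha|\le10$,
\[
\partial^\alpha q_\nu^{-1}\lesssim|\xi|^{-2-|\alpha|}(1+\nu|\xi|^2)^{-1},\qquad\partial^\alpha(q_\nu^{-1}-q_0^{-1})\lesssim\nu|\xi|^{-|\alpha|}.
\]
A dyadic decomposition in $\xi$ gives, for $x\neq0$,
\begin{align}
\nabla^ke_\nu&\lesssim|x|^{-1}(|x|+\sqrt\nu)^{-k}&&(k\le2),\label{eq:dip1}\\
\nabla^ke_\nu&\lesssim|x|^{-1-k},\qquad\nabla^k(e_\nu-e_0)\lesssim\nu|x|^{-3-k}&&(k\le4).\label{eq:dip2}
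\end{align}
Let $G_\nu$ be the Green function of $Q$ on $V(\Omega)$. We have $\partial_{y_j}G_\nu(x,y)=e_\nu(x-y)+w_y(x)$, where $Qw_y=0$ in $\Omega$. Define
\[
H_{\nu,j}(y)=(\partial_jw_y)(y),\qquad H_\nu=\sum_j\dot A_{jj}H_{\nu,j}.
\]

Let $f$ be any smooth function equal to $e_\nu(\cdot-y)$ outside a compact subset of $\Omega$. Let $\psi=Qf$, and let $u\in V(\Omega)$ solve $Qu=\psi$. Then $w_y=u-f$. Pairing $Qw_y=0$ with $e_\nu(\cdot-y)-f$ gives
\begin{equation}\label{eq:H}
H_{\nu,j}(y)=\int\psi u-\int\psi f=a(f,u)-a(f,f).
\end{equation}
Write $d=d(y)$, $\Lambda=d+\sqrt\nu$ and $\mathsf E=\Lambda^{-2}\log(2\Lambda/d)$. Our standard choice of $f$ is as follows. With a cutoff supported in $B(y,d/8)$, we replace $e_\nu(\cdot-y)$ near $y$ by its first order Taylor polynomial at $y+(d/8,0)$. By \eqref{eq:dip1}, $\n f_\nu^2\lesssim\mathsf E$. Hence $H_{\nu,j}(y)\lesssim\mathsf E$, and for $\nu>0$
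\begin{equation}\label{eq:L1}
\n{H_{\nu,j}}_{L^1(\Omega)}\lesssim\nu^{-1}.
\end{equation}

\begin{lemma}\label{l:near}
There are functions $H^0\lesssim\mathsf E$ and $H^1\lesssim\Lambda\mathsf E$ of $(j,\omega,\nu,\nn,d)$, independent of $\Omega$, such that for small $d>0$ and small $\nu\geq0$
\[
H_{\nu,j}(y)=H^0+\kappa H^1+\Ot(d^{-1/2}).
\]
Here $\nn$ and $\kappa$ are taken at the point of $\partial\Omega$ closest to $y$.
\end{lemma}

\begin{proof}
Put the origin at this point and let $\Pi=\{x\cdot\nn>0\}$. Take the standard $f$, and let $u_\Pi\in V(\Pi)$ solve $Qu_\Pi=\psi$. Then $\n{u_\Pi}^2_\nu\lesssim\mathsf E$.

We first show that $u_\Pi$ decays. For $R\geq3\Lambda$, define $v\in V(\Pi)$ by
\[
a(v,\phi)=\int_{|x|>R}\nabla\bar u_\Pi\cdot\nabla\phi+\nu\nabla^2\bar u_\Pi:\nabla^2\phi\qquad(\phi\in V(\Pi)).
\]
Then $Qv=0$ in $\Pi\cap B_R$ and $\n v_\nu\lesssim\n{u_\Pi}_{\nu,\{|x|>R\}}$. Let $\chi_\Lambda$ be a cutoff at scale $\Lambda$, equal to $1$ on $B_{2\Lambda}$ and supported in $B_{3\Lambda}$. By Poincar\'e's inequality and Lemma~\ref{l:lip},
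\[
\n{u_\Pi}^2_{\nu,\{|x|>R\}}=\int\psi v=a(f,\chi_\Lambda v)\lesssim\mathsf E^{1/2}\n v_{\nu,B_{3\Lambda}}\lesssim\mathsf E^{1/2}\frac\Lambda R\n v_\nu .
\]
So the left side is $\Ot(\mathsf E\Lambda^2R^{-2})$. Summing over dyadic $R$, we get
\begin{equation}\label{eq:decay}
\int(\Lambda+|x|)^{3/2}\mathcal E(u_\Pi)\lesssim\mathsf E\Lambda^{3/2}.
\end{equation}

Near $0$, the boundary is a graph $x_n=\varphi(x_t)=\kappa x_t^2/2+O(x_t^3)$. Let
\[
\Theta(x)=x+\chi_0(|x-y|/d)\,\varphi(x_t)\,\nn,
\]
where $\chi_0=0$ on $[0,\frac14]$ and $\chi_0=1$ on $[\frac12,\infty)$. We have $|D\Theta-I|\le C|x|$ and $|D^2\Theta|\le C$. On a small fixed ball $B$ around $0$, the map $\Theta$ is thus a diffeomorphism that takes $\Pi$ to $\Omega$. It is the identity near the support of $\psi$. If $p$ is supported in $B$, a change of variables gives
\[
a(p\circ\Theta^{-1},p'\circ\Theta^{-1})=a(p,p')+\kappa a_1(p,p')+a_2(p,p').
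\]
Here $a_1$ is the first variation of $a$ under the displacement $\frac12\chi_0x_t^2\nn$, so it does not depend on $\Omega$. Since $\sqrt\nu\le\Lambda$,
\[
|a_k(p,p')|\le C\int(\Lambda+|x|)^k\,\mathcal E(p)^{1/2}\mathcal E(p')^{1/2}\qquad(k=1,2).
\]

Let $\chi\in C_c^\infty(B)$ be a fixed cutoff equal to $1$ near $0$, and let $\tilde u=(\chi u_\Pi)\circ\Theta^{-1}\in V(\Omega)$. For $v\in V(\Omega)$ and $v'=v\circ\Theta$,
\[
a(\tilde u-u,v)=a(\chi u_\Pi,v')-a(u_\Pi,\chi v')+(\kappa a_1+a_2)(\chi u_\Pi,v').
\]
The difference of the first two terms is an integral over a fixed annulus. By \eqref{eq:decay} and Poincar\'e's inequality on this annulus, the right side is $\Ot(\mathsf E^{1/2}\Lambda^{3/4}\n v_\nu)$. Therefore $\n{u-\tilde u}^2_\nu\lesssim\mathsf E\Lambda^{3/2}$. The symmetry of $a$ and \eqref{eq:decay} now give
\begin{align*}
\int\psi u&=2\int\psi\tilde u-a(\tilde u,\tilde u)+a(u-\tilde u,u-\tilde u)\\
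&=\int\psi u_\Pi-\kappa\,a_1(u_\Pi,u_\Pi)+\Ot(\mathsf E\Lambda^{3/2}).
\end{align*}
Since $\mathsf E\Lambda^{3/2}\le Cd^{-1/2}$, the lemma follows from \eqref{eq:H}.
\end{proof}

We integrate this expansion in normal coordinates, where the Jacobian is $1-\kappa d$. The terms $H^0$ and $\kappa(H^1-dH^0)$ produce local terms, and $dH^1\lesssim1$. Hence, for small $\rho$,
\begin{equation}\label{eq:collar}
\rel{\int_{\rho'<d<\rho}H_\nu}\lesssim\rho^{1/2}\qquad(0<\rho'<\rho,\ \nu\geq0).
\end{equation}
Away from the wall a crude estimate is enough.

\begin{lemma}\label{l:far}
If $d(y)\geq\rho\geq\nu^{1/4}$, then $H_\nu(y)-H_0(y)\lesssim\nu^{1/4}\rho^{-4}$.
\end{lemma}

\begin{proof}
Use \eqref{eq:H} with $f_\nu=\chi_0(|\cdot-y|/\rho)\,e_\nu(\cdot-y)$ and $\psi_\nu=Q_{\omega,\nu}f_\nu$. By \eqref{eq:dip2}, the norms of $\psi_\nu$ and $f_\nu$ in $L^2(\Omega)$ are $\Ot(\rho^{-2})$. Those of $\psi_\nu-\psi_0$ and $f_\nu-f_0$ are $\Ot(\nu\rho^{-4})$. Lemma~\ref{l:vv} then bounds the difference by $\Ot(\nu^{1/4}\rho^{-4}+\nu\rho^{-6})$.
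\end{proof}

\subsection{The inviscid Green function}\label{ss:green0}

\begin{lemma}\label{l:exact}
For fixed $\omega$, we have $\rel{\int_{d>\rho}H_0}\to\rel{F(\omega)}$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Normalize the welding so that $\Phi^+$ is bounded, and let $\phi^\pm=\Phi^\pm\circ\ell^\pm$. A fundamental solution of $Q_{\omega,0}$ is $c\log(\ell^+\ell^-)$, with $c=i/(4\pi\sqrt{1-\omega^2})$ \cite[\S4.3]{DWZ}. We claim that
\[
G_0(x,y)=c\log\frac{(\phi^+(x)-\phi^+(y))(\phi^-(x)-\phi^-(y))}{(\phi^+(x)-\phi^-(y))(\phi^-(x)-\phi^+(y))}.
\]
The cross-ratio is finite and non-zero for $x\neq y$, and it equals $1$ for $x\in\partial\Omega$. So it has a single-valued logarithm that vanishes on $\partial\Omega$. This logarithm is locally the sum of a holomorphic function of $\ell^+$ and one of $\ell^-$, and it has the right singularity. This proves the claim.

Let $R(x,y)$ be $G_0$ minus the fundamental solution. On the diagonal,
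\[
L_x^\pm L_y^\pm R=\frac c6\,(S\Phi^\pm)\circ\ell^\pm,\qquad(L_x^\pm L_y^\mp R)\,\dd\ell^+\wedge\dd\ell^-=c\,\dd\Big(\frac{\dd\phi^+}{\phi^+-\phi^-}\Big).
\]
We have $A_\omega\xi\cdot\xi=-\frac4\omega\xi(L^+)\xi(L^-)$. Differentiating in $\omega$ and using \eqref{eq:basic}, we find
\[
H_0=\frac{4\beta}\omega\sum_\pm L_x^\pm L_y^\pm R+c'(\omega)\sum_\pm L_x^\pm L_y^\mp R,
\]
where $c'$ does not depend on $\Omega$.

Consider the first sum. Let $f$ be holomorphic near $\ell^\pm(\overline\Omega)$. By Stokes' formula,
\[
\int_\Omega f(\ell^\pm)\,\dd\ell^+\wedge\dd\ell^-=\mp\int_{\T}Z^\mp f(Z^\pm)\,\dd Z^\pm=\frac1{2\beta}\int_{\T}W^\pm f(Z^\pm)\big((Z^\pm)'\big)^2\,\dd\theta .
\]
For the second equality, move the contour across $U^\pm$, pull back by $\gamma^\pm$, average the two expressions and use \eqref{eq:W}. For $f=S\Phi^\pm$, the chain rule gives $f(Z^\pm)((Z^\pm)')^2=S\Phi-SZ^\pm$. Collecting constants, we see that the first part of $H_0$ has integral $F_\Omega(\omega)$.

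For the second sum, we must integrate $\dd\phi^+/(\phi^+-\phi^-)$ over $\{d=\rho\}$. Parametrize $\partial\Omega$ by arclength, with unit tangent $\mathbf t$. At the point $z(s)+\rho\nn$ we have $\phi^\pm=\Phi(s^\pm)$, where
\[
s^\pm=s+\rho\,v_\pm-\tfrac12\rho^2\kappa\,v_\pm^3+O(\rho^3),\qquad v_\pm=\ell^\pm(\nn)/\ell^\pm(\mathbf t).
\]
The $v_\pm$ are distinct and depend only on $\nn$. Hence
\[
\frac{\dd\phi^+}{\phi^+-\phi^-}=\Big(\frac1{s^+-s^-}+\frac{\Phi''}{2\Phi'}+O(\rho)\Big)\dd s^+=\Big(\frac{c_1(\nn)}\rho+\kappa c_2(\nn)+\frac{\Phi''}{2\Phi'}+O(\rho)\Big)\dd s .
\]
Since $\int\Phi''/\Phi'\,\dd s=2\pi i$, the integral is a local term plus $O(\rho)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:proof}

Let $T_\omega=\nabla Q_{\omega,\nu}^{-1}\nabla^*$. Coercivity gives $\n{T_\omega}\lesssim1$, and the resolvent identity gives
\begin{equation}\label{eq:res}
(I+K_\nu A_\omega)^{-1}=I-T_\omega A_\omega,\qquad T_\omega=K_\nu-T_\omega A_\omega K_\nu .
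\end{equation}
So $T_\omega$ has Hilbert--Schmidt norm $\Ot(\nu^{-1})$, and $T_\omega-K_\nu$ has trace norm $\Ot(\nu^{-2})$. Fix a small $r>0$ and let $\omega_0=\lambda+ir/8$.

\begin{proof}[Proof of Proposition \ref{p:trace}]
By \eqref{eq:res},
\[
\dot{\mathcal D}_\nu/\mathcal D_\nu=\tr\big((T_\omega-K_\nu)\dot A\big)=\sum_j\dot A_{jj}\big(\tr(T_\omega-T_{\omega_0})_{jj}+\tr(T_{\omega_0}-K_\nu)_{jj}\big).
\]
The kernel of $(T_\omega)_{jj}$ is $\partial_je_\nu(x-y)+\partial_jw_y(x)$. The difference of the functions $\partial_je_\nu$ at $\omega$ and $\omega_0$ has an integrable Fourier transform. So $(T_\omega-T_{\omega_0})_{jj}$ has a continuous kernel on $\Omega\times\Omega$, with integrable diagonal by \eqref{eq:L1}. Its trace is the integral of this diagonal, and the terms $\partial_je_\nu$ contribute a universal multiple of $|\Omega|$. Since $\dot A=\operatorname{diag}(1,1+\omega^{-2})$, we obtain
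\[
\rel{\dot{\mathcal D}_\nu/\mathcal D_\nu}=\rel{\int H_\nu}+c_\nu+c_\nu'\omega^{-2},\qquad c_\nu,c'_\nu=O(\nu^{-2}).
\]
Use \eqref{eq:collar} for $H_\nu$ and for $H_0$, with $\rho'\to0$, together with Lemmas~\ref{l:far} and~\ref{l:exact}. This gives $\rel{\int H_\nu}=\rel F+\Ot(\rho^{1/2}+\nu^{1/4}\rho^{-4})$. Take $\rho=\nu^{1/18}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma~\ref{l:dense}, it is enough to prove the second statement. So let $m\geq2$.

The bound $\log|\det_2(I+X)|\le\frac12\n X_{HS}^2$ gives $\log|\mathcal D_\nu|\le C\nu^{-2}$ for $|\omega-\omega_0|\le r$. If $(I+X)(I+Y)=I$, then $\det_2(I+X)\det_2(I+Y)=e^{\tr XY}$. So \eqref{eq:res} gives $\log|\mathcal D_\nu(\omega_0)|\geq-C\nu^{-2}$. By Jensen's formula, there are $O(\nu^{-2})$ eigenvalues $\omega_k$ with $|\omega_k-\omega_0|\le r/2$. By Landau's lemma \cite[\S3.9]{Ti},
\[
\frac{\dot{\mathcal D}_\nu(\omega)}{\mathcal D_\nu(\omega)}-\sum_k\frac1{\omega-\omega_k}=O(\nu^{-2})\qquad\text{for }|\omega-\omega_0|\le r/4 .
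\]
The same holds for $\Omega_1,\Omega_2,\Omega_3$. For these domains the sum is empty by Theorem~A, if $r$ and $\nu$ are small. Hence
\[
\Upsilon(\omega):=\rel{\dot{\mathcal D}_\nu/\mathcal D_\nu}-c_\nu-c_\nu'\omega^{-2}=\sum_k\frac1{\omega-\omega_k}+R_\nu(\omega),
\]
where $R_\nu$ is holomorphic and $O(\nu^{-2})$ in a fixed disc around $\lambda$.

Let $\epsilon=\nu^\alpha$, where $\alpha>0$ is an absolute constant, so small that the error in Proposition~\ref{p:trace} is $O(1)$ for $\im\omega\geq\epsilon/2$. Apply Proposition~\ref{p:sing} to the four domains. The holomorphic functions $\epsilon^{2-1/m}\Upsilon(\lambda+\epsilon\zeta)$ converge boundedly to $c\,\zeta^{1/m-2}$ on $|\zeta-i|\le\frac12$. So their derivatives at $i$ converge too. For each fixed $p$ and small $\nu$, it follows that
\[
\epsilon^{p+1}|\Upsilon^{(p)}(\lambda+i\epsilon)|\geq c_p\,\epsilon^{1/m-1}\geq c_p\,\epsilon^{-1/2},\qquad c_p>0 .
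\]
On the other hand $\im\omega_k<0$, so $|\lambda+i\epsilon-\omega_k|\geq\max(\epsilon,|\lambda-\omega_k|)$. Therefore
\[
\epsilon^{p+1}|\Upsilon^{(p)}(\lambda+i\epsilon)|\le p!\,\mathcal N_\nu(\lambda,\sqrt\epsilon)+C_p\,\nu^{-2}\epsilon^{(p+1)/2}.
\]
For $p\geq4/\alpha$ the last term goes to $0$. Thus $\mathcal N_\nu(\lambda,\nu^{\alpha/2})\geq c\,\nu^{-\alpha/2}$, and we may take $c_*=\alpha/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The equivalence of (i), (ii) and (iii) follows from Theorems~A and~\ref{th:main}. If $\lambda$ is Morse--Smale, every trajectory converges to a hyperbolic cycle and has a non-zero exponent. A parabolic point has exponent zero. If the rotation number is irrational, $\frac1k\log(b^k)'$ converges uniformly to a constant by unique ergodicity. This constant is $0$ because $\int(b^k)'=1$.

Suppose that the curvature is positive. Then $b_\lambda$ tends to the identity as $\lambda\to0$, but never has a fixed point. So its rotation number is not constant. By Herman's theorem \cite{He}, a smooth family of smooth circle diffeomorphisms with non-constant rotation number has irrational rotation number on a set of positive measure.
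\end{proof}

\section{Eigenvalues near a parabolic ray}\label{s:ladder}

In this section we prove Theorem~\ref{th:ladder}, whose hypotheses are in force. We set $h=\nu^{1/4}$, and $\ell^\pm,L^\pm,\gamma^\pm,g$ are taken at $\omega=\lambda$. We deform the problem in \S\ref{ss:deform}, identify its limit in \S\ref{ss:beam}, and conclude in \S\ref{ss:end}. Norms without an index are $L^2$ norms.

\subsection{A degenerate complex deformation}\label{ss:deform}

The averaging and the interpolation in the next proof are those of \cite[\S\S2.2--2.3]{JW}.

\begin{lemma}\label{l:escape}
There is a real-analytic vector field $X$ near $\overline\Omega$, tangent to $\partial\Omega$, with
\begin{equation}\label{eq:X}
X\ell^\pm=v_\pm(\ell^\pm)+w_\pm(\ell^\pm)\,\ell^\mp .
\end{equation}
The function $w_\pm$ is positive on $\ell^\pm(\overline\Omega)$, except at the values of $\ell^\pm$ at parabolic points. At these values $w_\pm$ has a zero of order exactly two, and $v_\pm$ vanishes.
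\end{lemma}

\begin{proof}
Let $\chi$ be equal to $1$ near the periodic points, supported close to them, and non-increasing away from each of them. For $X_0=\chi D'\partial_\theta$,
\[
X_0-g^*X_0=\frac1{g'}\Big(\chi\,(g'D'-D'\circ g)+(\chi-\chi\circ g)\,D'\circ g\Big)\partial_\theta .
\]
The function $g'D'-D'\circ g$ equals $(D')^2>0$ at a hyperbolic point. Near a parabolic point where $D\sim a\theta^2$, it equals $2a^2\theta^2+O(\theta^3)$. The second product is non-negative, since $D'>0$ exactly on the sides of a fixed point where $g$ repels.

Call a vector field on $\T$ \emph{good} if it is positive except for zeros of order exactly two at the parabolic points. Every orbit converges to a periodic one. So for $K$ large and $X_1=\sum_{k<nK}(b^k)^*X_0$, the field
\[
E=X_1-b^*X_1=\sum_{k<K}(g^k)^*(X_0-g^*X_0)
\]
is good. It stays good if we replace $X_1$ by a $C^2$-close real-analytic field with the same $1$-jets at the parabolic points. Let $X=2X_1+(\gamma^+)^*X_1+(\gamma^-)^*X_1$. This field vanishes at the parabolic points, and
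\[
(\gamma^+)^*X-X=(b^{-1})^*E-(\gamma^-)^*E,\qquad X-(\gamma^-)^*X=E-(\gamma^-)^*E
\]
are good. On $\T$, define
\[
w_\pm=\frac{(X-(\gamma^\pm)^*X)Z^\pm}{Z^\mp-Z^\mp\circ\gamma^\pm},\qquad v_\pm=XZ^\pm-w_\pm Z^\mp .
\]
The simple zeros at characteristic points cancel, so these functions are real-analytic. They are $\gamma^\pm$-invariant, hence real-analytic functions of $Z^\pm$ by the Morse lemma. By \eqref{eq:sign} they have the stated signs and zeros. Formula \eqref{eq:X} now extends $X$.
\end{proof}

Let $\Xi_t$ be the flow of $X$. For real $t$, set $a^t(u,v)=a(u\circ\Xi_t^{-1},v\circ\Xi_t^{-1})$. Let $Q^t$, $A^t_\omega$ and $K^t_\nu$ be the corresponding objects, so that
\[
A^t_\omega=\det(D\Xi_t)\,(D\Xi_t)^{-1}A_\omega(D\Xi_t)^{-T}.
\]
They extend holomorphically to $t$ in a disc independent of $\nu$. For real $t$, the operator $K^t_\nu A_\omega^t$ is conjugate to $K_\nu A_\omega$ by the pullback of $1$-forms. By analytic continuation,
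\begin{equation}\label{eq:invar}
\mathcal D_\nu(\omega)={\det}_2(I+K_\nu^tA_\omega^t)
\end{equation}
for small complex $t$. From now on $t=i\tau$ with $\tau>0$ small and fixed, $\Xi=\Xi_t$, and $a^t,Q^t$ are taken at $\omega=\lambda$.

\begin{lemma}\label{l:coercive}
For $u\in H_0^2(\Omega)$ and small $h$,
\[
\sum_\pm\n{w_\pm^{1/2}L^\pm u}^2+h^2\n{\nabla u}^2+h^4\n{\nabla^2u}^2\le C\im a^t(u,\bar u).
\]
\end{lemma}

\begin{proof}
Let $\mu_\pm=L^\mp(\ell^\pm\circ\Xi)/L^\pm(\ell^\pm\circ\Xi)$ and $\xi_\pm=\xi(L^\pm)$. Cramer's rule gives
\begin{equation}\label{eq:At}
\frac\lambda4A_\lambda^t\xi\cdot\xi=-\xi_+\xi_-+\frac{\mu_+\xi_+^2+\mu_-\xi_-^2-2\mu_+\mu_-\xi_+\xi_-}{1-\mu_+\mu_-}.
\end{equation}
If $w_\pm(c)=0$, then \eqref{eq:X} implies
\begin{equation}\label{eq:flow}
\ell^\pm\circ\Xi_t-c=e^{tv_\pm'(c)}(\ell^\pm-c)+O\big(|t|(\ell^\pm-c)^2\big).
\end{equation}
So $\mu_\pm/w_\pm$ is analytic in $(t,x)$, and \eqref{eq:X} gives $\mu_\pm=tw_\pm(1+O(t))$. The real symmetric form $\im A^t_\lambda$ is thus bounded below by $c\tau(w_+\xi_+^2+w_-\xi_-^2)$.

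The viscous part of $a^t(u,\bar u)$ is $ih^4(1+O(\tau))\n{\nabla^2u}^2$. Finally, the one-dimensional uncertainty inequality reads $h^2\n f^2\le C(\n{w_\pm^{1/2}f}^2+h^4\n{f'}^2)$. We apply it to $L^\pm u$ in the variable $\ell^\pm$.
\end{proof}

In particular, $T_h=h^2\nabla(Q^t)^{-1}\nabla^*$ is bounded on $L^2(\Omega;\C^2)$, uniformly in $h$.

\subsection{The limiting operator}\label{ss:beam}

To lighten notation, assume that there is one parabolic closed ray. If there are several, every construction below is made for each ray, and $L^2(\R)$ is replaced by a direct sum. Sides of different rays do not interact, for the same reason as different sides of one ray in \eqref{eq:gram}.

Indices $j$ are taken modulo $2n$. The side $[p_{j-1},p_j]$ is a level set of one of the forms $\ell^\pm$. Let $y_j$ be an affine function of this form that vanishes on the side. Let $s_j$ be the affine function of the other form with $s_j(p_{j-1})=0$ and $s_j(p_j)=1$. We normalize $y_1$ to have derivative $1$ along $\partial\Omega$ at $p_0$, and the other $y_j$ by
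\[
y_{j+1}=y_j+a_jy_j^2+O(y_j^3)\quad\text{on $\partial\Omega$ near }p_j .
\]
This is consistent because $(b^n)'(p_0)=1$, and it defines numbers $a_j$ with $\sum_ja_j=\frac12(b^n)''(p_0)$.

Put $c_\lambda=2\sqrt{1-\lambda^2}$. We have $|\nabla y_j|=\rho_j^{-1}$ and $\dd x=l_j\rho_j|\dd s_j\dd y_j|$. Also $A_\lambda\nn\cdot\nn=ik_j^2$ at $p_j$. From \eqref{eq:basic} and \eqref{eq:sign},
\begin{equation}\label{eq:geom}
Q_{\lambda,0}=-\frac{c_\lambda}{l_j\rho_j}\partial_{s_j}\partial_{y_j},\qquad U_j:=\partial_\nn(y_j-y_{j+1})(p_j)=\frac{ic_\lambda}{\sigma_jk_j^2}.
\end{equation}
The signs do not depend on $j$, because the type of the side and the orientation of $y_j$ along the wall both alternate.

By \eqref{eq:flow}, $y_j\circ\Xi=\vartheta y_j+O(\tau y_j^2)$ with $\vartheta=1+O(\tau)$. The number $\vartheta$ is the derivative of $\Xi$ along the wall at either end of the side, so it does not depend on $j$. Moreover $\Xi$ fixes the vertices. Hence, on the $j$th side,
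\begin{equation}\label{eq:side}
(D\Xi)^T\nabla y_j=\vartheta\nabla y_j,\qquad\int_0^1\det D\Xi\,\dd s_j=\vartheta .
\end{equation}

Introduce the operators in one variable $Y$
\[
\mathcal L_j=-i\,l_j\rho_j^{-3}\partial_Y^2+c_\lambda\big(a_jY^2-U_j/k_j\big),\qquad\mathcal L=\sum_j\mathcal L_j,
\]
and let $\mathcal L_\vartheta$ be obtained from $\mathcal L$ by replacing $Y$ with $\vartheta Y$. This is a complex harmonic oscillator. On its maximal domain in $L^2(\R)$ it has compact resolvent, and its spectrum consists of the algebraically simple eigenvalues $-2M\zeta_{\mathcal O,q}$, $q\geq0$ \cite[\S3]{Sj74}. They have positive imaginary part, so $\mathcal L_\vartheta$ is invertible.

Write $Y_j=y_j/h$. For a small fixed $r_0$, define uniformly bounded maps $L^2(\R)\to L^2(\Omega;\C^2)$ by
\[
J_{h,j}f=(-1)^jh^{-1/2}\,1_{\{|y_j|<r_0\}}f(Y_j)\nabla y_j,\qquad J_h=\sum_jJ_{h,j}.
\]
Let $J_h^T$ be the transpose. Then
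\begin{equation}\label{eq:gram}
J_h^T\dot A_\lambda^tJ_h\to2M\vartheta^{-1}\quad\text{strongly.}
\end{equation}
Indeed, take $f\in C_c(\R)$. The diagonal terms converge by \eqref{eq:side}, since $\dot A_\lambda\nabla y_j\cdot\nabla y_j=2\rho_j^{-2}$. Distinct parallel sides have disjoint strips, and transversal sides contribute $O(h^{1/2})$.

\begin{proposition}\label{p:limit}
As $h\to0$, we have $T_h-\vartheta J_h\mathcal L_\vartheta^{-1}J_h^T\to0$ in operator norm.
\end{proposition}

For the proof, take a sequence $h\to0$ and vector fields $\mathbf F=\mathbf F_h$ with $\n{\mathbf F}\le1$. After extraction, $J_h^T\mathbf F$ converges weakly to some $f_*$. Let $u=h^2(Q^t)^{-1}\nabla^*\mathbf F$, so that $\nabla u=T_h\mathbf F$. By Lemma~\ref{l:coercive},
\begin{equation}\label{eq:apriori}
h^{-1}\n{w_\pm^{1/2}L^\pm u}+\n{\nabla u}+h\n{\nabla^2u}\le C .
\end{equation}

\begin{lemma}\label{l:compact}
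After extraction, there are $f_j\in L^2(\R)$ such that $\nabla u-\sum_jJ_{h,j}f_j\to0$ in $L^2$.
\end{lemma}

\begin{proof}
We treat $L^+u$; the case of $L^-u$ is symmetric. Consider the strips $\{|Y_j|<R\}$ around the sides on which $\ell^+$ is constant. By \eqref{eq:apriori}, the norm of $L^+u$ outside them is $O(1/R)$. On a slightly larger strip, \eqref{eq:At} and \eqref{eq:apriori} put the equation in the form
\[
L^-(L^+u+r)=\dv r_1+\dv\dv r_2,
\]
where $r=O(h)$, $r_1=O_R(h^2)$ and $r_2=O(h^3)$ in $L^2$.

Mollify at scale $\eta=h^{5/4}$. This changes $L^+u$ by $O(\eta\n{\nabla^2u})=o(1)$. Since $u\in H_0^2$, the same bound holds for the norm of $\nabla u$ on $\{d<C\eta\}$. On $\{d>\eta\}$, the mollified right side is $O_R(h^2\eta^{-1}+h^3\eta^{-2})=o(1)$. By Poincar\'e's inequality in $s_j$, the function $\partial_{y_j}u$ is within $o(1)$, in $L^2$ of the strip, of its mean over $\frac13<s_j<\frac23$.

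Write this mean as $(-1)^jh^{-1/2}f_j^h(Y_j)$. By \eqref{eq:apriori}, $f_j^h$ is bounded in $H^1(-R,R)$, with a bound independent of $R$. We conclude by Rellich's theorem and a diagonal argument.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
We show that all the $f_j$ equal $\vartheta\mathcal L_\vartheta^{-1}f_*$. This is enough, since $\mathcal L_\vartheta^{-1}$ is compact and the sequence $\mathbf F$ is arbitrary.

Let $\psi(Y)$ be a polynomial times $e^{-Y^2/2\vartheta^2}$. We use test functions $\phi\circ\Xi$, where $\phi$ is given by a holomorphic formula. They satisfy
\[
Q^t(\phi\circ\Xi)=\det(D\Xi)\,(Q_{\lambda,\nu}\phi)\circ\Xi .
\]
We have $y_j\circ\Xi=(1+O(\tau))y_j$, and $d\circ\Xi=(1+O(\tau))d$ near the wall, where $d$ is extended holomorphically. So composition with $\Xi$ preserves the Gaussian and exponential decay used below. It also preserves Taylor expansions along the wall, because $\Xi$ maps $\partial\Omega$ into its complexification.

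Integration by parts, Lemma~\ref{l:compact} and \eqref{eq:side} give
\begin{equation}\label{eq:pair}
-\frac{(-1)^j}{l_j\rho_j\sqrt h}\int_\Omega u\,\big(\partial_{y_j}[\psi(Y_j)]\big)\circ\Xi\,\det D\Xi\,\dd x\to\int_\R f_j(Y)\psi(\vartheta Y)\,\dd Y .
\end{equation}
The left side remains bounded if $\psi(Y_j)$ is multiplied by $s_j$.

\smallskip\noindent\emph{Step 1: boundary errors.} Let $\mathcal S$ denote any function on $\partial\Omega$ whose derivative of order $k$ is $O(h^{-k}(1+\delta/h)^{-p})$ for all $k,p$, where $\delta$ is the distance to the vertices. Suppose that a smooth function $\varphi$ satisfies $\varphi=h^{5/2}\mathcal S$ and $\partial_\nn\varphi=h^{1/2}\mathcal S$ on $\partial\Omega$. We claim that
\begin{equation}\label{eq:test}
\int_\Omega u\,Q^t\varphi=h^2\int_\Omega\mathbf F\cdot\nabla\varphi+O(h^3).
\end{equation}
Let $r=(\varphi_{|\partial\Omega}+d\,\partial_\nn\varphi_{|\partial\Omega})\chi(d/h^2)$, with $\chi$ a cutoff equal to $1$ near $0$. Then $\varphi-r\in H_0^2$ is an admissible test function, $\n{\nabla r}=O(h^2)$ and $\n{\nabla^2r}=O(1)$. On the support of $r$, the norm of $\nabla u$ is at most $Ch^2\n{\nabla^2u}=O(h)$. So $a^t(u,r)=O(h^3)$, which proves the claim.

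\smallskip\noindent\emph{Step 2: the profiles agree.} Let
\[
\phi=h^{3/2}\big(s_j\psi(Y_j)-(1-s_{j+1})\psi(Y_{j+1})\big).
\]
Then $\phi\circ\Xi$ satisfies the hypotheses of Step~1, and its gradient is $O(h)$ in $L^2$. Divide \eqref{eq:test} by $h^2$, and use \eqref{eq:geom} and \eqref{eq:pair}. The viscous term contributes $O(h)$, and we obtain $\int(f_j-f_{j+1})(Y)\psi(\vartheta Y)\,\dd Y=0$. The functions $\psi(\vartheta\,\cdot)$ include all Hermite functions. So the $f_j$ are all equal to one function $f$.

\smallskip\noindent\emph{Step 3: the equation for $f$.} Let $\Psi$ be a primitive of $\psi$, and set
\begin{align*}
\phi_j&=h^{1/2}\Psi(Y_j)+h^{3/2}s_j\big(a_jY_j^2-U_j/k_j\big)\psi(Y_j),\\
\phi_j^{\rm w}&=h^{3/2}(U_j/k_j)\,\psi(Y_j)\,e^{-k_jd/h^2},\qquad\phi=\sum_j(-1)^j(\phi_j+\phi_j^{\rm w}).
\end{align*}
After composition with $\Xi$, the wall layer $\phi_j^{\rm w}$ is cut off to a fixed neighbourhood of $p_j$. This creates only $O(h^\infty)$ errors.

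On the wall near $p_j$,
\[
\Psi(Y_j)-\Psi(Y_{j+1})=-ha_jY_j^2\psi(Y_j)+h^2\mathcal S,\qquad s_j-1=O(y_j),\quad s_{j+1}=O(y_j).
\]
So there $\phi_j-\phi_{j+1}+\phi_j^{\rm w}=h^{5/2}\mathcal S$. Its normal derivative is $h^{1/2}\mathcal S$, by the definition of $U_j$. Away from the ends of the $i$th side, $\phi_i$ is locally constant on the wall up to $O(h^\infty)$. After subtraction of a constant, $\phi\circ\Xi$ therefore satisfies the hypotheses of Step~1. Moreover,
\[
\nabla(\phi\circ\Xi)=\vartheta J_h[\psi(\vartheta\,\cdot)]+o(1)\quad\text{in }L^2 .
\]

We have $A_\lambda\nabla d\cdot\nabla d=ik_j^2+O(|y_j|+d)$, so the leading terms of $Q_{\lambda,\nu}\phi_j^{\rm w}$ cancel. What remains is $O(h^{-3/2}e^{-c(Y_j^2+d/h^2)})$, and its product with $d^2$ is $O(h^4)$ in $L^2$. By Hardy's inequality $\n{u/d^2}\le C\n{\nabla^2u}$, the wall layers contribute $O(h^3)$ to the left side of \eqref{eq:test}. Finally, \eqref{eq:geom} gives
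\[
Q_{\lambda,\nu}\phi_j=-\frac{h^{3/2}}{l_j\rho_j}\,\partial_{y_j}\big[(\mathcal L_j\psi)(Y_j)+hs_j\psi_1(Y_j)+h^2\psi_2(Y_j)\big],
\]
with $\psi_1,\psi_2$ of the same type as $\psi$. Divide \eqref{eq:test} by $h^2$ and use \eqref{eq:pair}. We obtain
\[
\int f\,\mathcal L_\vartheta[\psi(\vartheta\,\cdot)]\,\dd Y=\vartheta\int f_*\,\psi(\vartheta\,\cdot)\,\dd Y .
\]
Hermite functions span a dense subspace of the Schwartz space. So $\mathcal L_\vartheta f=\vartheta f_*$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{th:ladder}}\label{ss:end}

Let $\omega=\lambda+h^2\zeta$ with $|\zeta|\le R$. We have
\[
I+K_\nu^tA_\omega^t=(I+K^t_\nu A_\lambda^t)\,\mathcal B_h(\zeta),\qquad\mathcal B_h(\zeta)=I+h^{-2}T_h(A_\omega^t-A_\lambda^t),
\]
and the first factor is invertible by Lemma~\ref{l:coercive}. By \eqref{eq:invar}, the eigenvalues correspond, with multiplicity, to the characteristic values of $\mathcal B_h$.

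Put $\mathcal X_h=\vartheta J_h\mathcal L_\vartheta^{-1}$ and $\mathcal Y_h=J_h^T\dot A^t_\lambda$. Proposition~\ref{p:limit} gives $\mathcal B_h(\zeta)=I+\zeta\mathcal X_h\mathcal Y_h+o(1)$ in norm. The family $I+\zeta\mathcal X_h\mathcal Y_h$ has the same characteristic values and multiplicities as $I+\zeta\mathcal Y_h\mathcal X_h$, and
\[
(I+\zeta\mathcal X_h\mathcal Y_h)^{-1}=I-\zeta\mathcal X_h(I+\zeta\mathcal Y_h\mathcal X_h)^{-1}\mathcal Y_h .
\]
By \eqref{eq:gram} and the compactness of $\mathcal L_\vartheta^{-1}$, the family $I+\zeta\mathcal Y_h\mathcal X_h$ converges in norm to $I+2M\zeta\mathcal L_\vartheta^{-1}$. The characteristic values of the limit are the $\zeta_{\mathcal O,q}$. So the inverses above are uniformly bounded on any circle that avoids these points.

The Rouch\'e theorem of Gohberg and Sigal \cite{GS} now shows that, for small $h$, the family $\mathcal B_h$ has as many characteristic values inside such a circle as the limit. Apply this to $|\zeta|=R$ and to arbitrarily small circles around each $\zeta_{\mathcal O,q}$.\qed

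\end{document}
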